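\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,enumerate}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sign}{sign}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\LL{\mathcal{L}}
\def\VV{\mathcal{V}}
\def\e{\varepsilon}
\def\HS{\mathrm{HS}}
\def\tran{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Small ball probabilities in arbitrary norms]{Small ball probabilities for linear images of random signs in arbitrary norms}
\author{Claude}
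\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a vector of independent random signs and let $A$ be a linear map into a normed space. We determine the largest probability that $AX$ falls in a ball of a given radius, up to absolute constants in the radius and in the exponent. The result holds for all maps, norms and dimensions, and for all values of the probability. In geometric terms, if a translate of a symmetric convex set $K$ contains a fraction $e^{-k}$ of the vertices of the cube, then there is a rational subspace of codimension $O(k)$ and height $e^{O(k)}$ on which a constant dilate of $K$ occupies a fraction $e^{-O(k)}$ of the solid cube. The converse holds by the pigeonhole principle.
\end{abstract}

\maketitle

\section{Introduction}

How likely is a linear image $AX$ of a random vector with independent coordinates to fall in a small ball? For Euclidean balls, Rudelson and Vershynin \cite{RV images} proved a dimension-free upper bound in terms of the stable rank of $A$. It rests on the following fact.

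\begin{theorem}[Rudelson--Vershynin \cite{RV images}]\label{thm: RV}
If a random vector in $\R^n$ has independent coordinates with densities bounded by $1$, then its orthogonal projection onto any $d$-dimensional subspace has density bounded by $C^d$.
\end{theorem}

For continuous distributions the question is thus one about volume, and the extremal case is the uniform distribution on the unit cube $Q=[-\frac12,\frac12]^n$; see \cite{LPP}. For discrete distributions the answer also depends on the arithmetic of $A$. This is the subject of Littlewood--Offord theory, whose inverse theorems have been confined to spaces of fixed dimension or to the Euclidean norm.

In this paper we give a two-sided answer for random signs in every normed space. It can be summarized as follows.

\begin{quote}
{\em A convex set contains many vertices of the cube exactly when it has a section that is both arithmetically simple and large in volume.}
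\end{quote}

The letters $C,c,C_1,c_1,\ldots$ stand for positive absolute constants. The unnumbered ones may change from line to line.

\subsection{Random signs}

From now on $X$ is uniformly distributed in $\{-1,1\}^n$. For a random vector $Z$ and a closed convex set $K=-K$, define the {\em concentration function}
$$
\LL(Z,K)=\sup_u \P\{Z\in u+K\}.
$$
If $A$ maps $\R^n$ into a normed space with unit ball $B$, and $K=\{x:\|Ax\|\le t\}$, then
$$
\LL(X,K)\le \LL(AX,tB)\le \LL(X,2K).
$$
So it is enough to study $\LL(X,K)$ for $K\subset\R^n$.

A subspace $V\subset\R^n$ is {\em rational} if it is spanned by integer vectors. Its {\em height} $\hgt(V)\ge1$ is the determinant of the lattice $V\cap\Z^n$. We write $|\cdot|$ for the volume in the relevant subspace; the zero subspace has height and volume $1$. Put
$$
\VV(K)=\sup_{V \text{ rational}}\ \frac{|K\cap V\cap Q|}{2^{\codim V}\,\hgt(V)} .
$$

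\begin{theorem}[Concentration function of random signs]\label{thm: main}
For every $n$ and every closed symmetric convex set $K\subset\R^n$,
$$
\VV(K/4)\le \LL(X,K)\le e\cdot\VV(CK)^{c}.
$$
\end{theorem}

The lower bound is an application of Blichfeldt's lemma. The upper bound says that this lemma accounts for all concentration. We prove it in the following form.

\begin{theorem}[Inverse theorem]\label{thm: inverse}
Let $K\subset\R^n$ be a closed symmetric convex set, and assume that $\LL(X,K)\ge e^{-k}$ for some $k\ge1$. Then there is a rational subspace $V$ such that
$$
\codim V\le Ck,\qquad \hgt(V)\le e^{Ck},\qquad |CK\cap V\cap Q|\ge e^{-Ck}.
$$
\end{theorem}

\begin{remark}[Special cases]
The term $V=\R^n$ in $\VV(K)$ is the small ball probability of the uniform distribution on $Q$. At the other extreme, if $K$ is a subspace then only $V\subset K$ contribute, and the theorem describes the atoms of $AX$. If $K$ is the slab $\{|\ip{a}{x}|\le t\}$, then Theorems~\ref{thm: inverse} and \ref{thm: RV} place $a$ within distance $e^{Ck}t$ of the rational subspace $V^\perp$. An arbitrary system of inequalities $|\ip{a_j}{x}|\le t_j$ is covered as well, with no dependence on the number of inequalities.
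\end{remark}

\subsection{Consequences}

The proof also shows that a single heavy ball forces nearly the whole distribution into few balls.

\begin{theorem}[From one ball to the whole distribution]\label{thm: cover}
Under the assumptions of Theorem~\ref{thm: inverse}, there are at most $e^{Ck}$ translates of $CK$ whose union contains $X$ with probability at least $1-e^{-k}$.
\end{theorem}

The inverse theorem extends to general distributions, under the kind of hypothesis used in \cite{RV images}. The coordinates then have to be measured in suitable units.

\begin{corollary}[General distributions]\label{cor: general}
Let $\xi=(\xi_1,\ldots,\xi_n)$ have independent coordinates with $\LL(\xi_i,[-1,1])<1/2$. If $\LL(\xi,K)\ge e^{-k}$, $k\ge1$, then the conclusion of Theorem~\ref{thm: inverse} holds for $D^{-1}K$, where $D$ is some diagonal matrix with diagonal entries at least $1$.
\end{corollary}

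\subsection{Earlier work}

The study of concentration functions through the arithmetic of the coefficients goes back to Hal\'asz \cite{Halasz} and Arak \cite{Arak}; see \cite{GZ} for Arak's inequalities. The inverse theorems of Tao and Vu \cite{TV} and Nguyen and Vu \cite{NV} apply in a fixed dimension to probabilities at least $n^{-O(1)}$. They place most coefficients near a generalized arithmetic progression. In that range the theorem of \cite{NV} has the sharp power of the probability, which Theorem~\ref{thm: inverse} does not.

Exponentially small probabilities can be reached with the least common denominator of Rudelson and Vershynin \cite{RV square, RV rectangular} and with the counting method of \cite{FJLS}. These give upper bounds, for atoms or Euclidean balls, and do not characterize the probability. Theorem~\ref{thm: cover} is related to a question studied by Jain, Sah and Sawhney \cite{JSS}, who bound the number of subset sums in terms of the largest atom.

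For general norms, the {\em typical} size of $\|AX\|$ is described by the Bernoulli theorem of Bednorz and Lata{\l}a \cite{BL}. Theorem~\ref{thm: main} addresses the corresponding problem for small balls. For Gaussian vectors, where there is no arithmetic, small balls are governed by metric entropy; see \cite{KuL} and the recent paper \cite{Mourtada}.

Theorem~\ref{thm: inverse} can also be read as a reverse Minkowski theorem: many lattice points force a section of large volume. The Euclidean theorem of this kind is due to Regev and Stephens-Davidowitz \cite{RS}, and results for convex bodies appear in \cite{RR, LRR}. The losses in these results are measured by the ambient dimension. Our losses must depend on $k$ alone, since a factor $C^n$ exceeds the whole range of $\LL(X,K)$.

\subsection{The method}

The proof has an arithmetic part and a geometric part.

The arithmetic part, in Section~\ref{s: ellipsoids}, treats the sets $\{\|Ax\|_2\le\sqrt k\}$ where $A$ has $k$ rows. As in the work of Hal\'asz, Fourier analysis shows that a Gaussian vector in the row space of $A$ is often close to a lattice. A correlation inequality of Ginibre \cite{Ginibre} makes it close in every coordinate at once. Rounding then respects addition, so the rounded vectors form a set with small doubling. The weak polynomial Freiman--Ruzsa theorem \cite{GGMT} puts many of them in a lattice of rank $O(k)$, where a reverse Minkowski theorem costs only $e^{O(k)}$.

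The geometric part reduces an arbitrary $K$ to this case. Replacing $K$ by its $M$-ellipsoid would cost $C^n$. We show instead that $K$ is thin in only $O(k)$ directions, and we use an $M$-ellipsoid in these directions alone. Let $B_2$ and $B_\infty$ be the unit balls of $\ell_2^n$ and $\ell_\infty^n$, and set
$$
L_m=B_\infty\cap\sqrt m\,B_2 .
$$
Let $N(S,K)$ be the least number of translates of $K$ needed to cover $S$.

\begin{theorem}[Few thin directions]\label{thm: thin}
Let $K\subset\R^n$ be a symmetric convex body with $\E\dist(X,K)^2\le k$, where $k\ge1$. Then there is a subspace $E$ of codimension at most $Ck$ such that
$$
N(L_m\cap E,\,CK)\le e^{Cm}\quad\text{for all } m\ge k.
$$
\end{theorem}

Here $\dist$ is the Euclidean distance. The hypothesis does not see directions in which $K$ is extremely thin, so these directions have to be located exactly. In Section~\ref{s: thin} we do this by minimizing the volume of a projection, and Theorem~\ref{thm: RV} bounds the dimension of the minimizer. On the remaining subspace, a constant dilation of $K$ reduces the distance from $X$ by a constant factor. To see this we isolate the linear part of the nearest point map with a noise operator, an idea familiar from Pisier's work on $K$-convexity \cite{Pisier}. In Section~\ref{s: covering} we iterate this step and use hypercontractivity to obtain the covering. The two parts are combined in Section~\ref{s: proof}.

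\section{Deduction of Theorem~\ref{thm: main} and Corollary~\ref{cor: general} from Theorem~\ref{thm: inverse}}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Fix a rational subspace $V$, and let $\Omega=(K/4)\cap V\cap[-\frac12,\frac12)^n$. The lattice $\Gamma=\frac12(V\cap\Z^n)$ has determinant $2^{-\dim V}\hgt(V)$. Averaging over its cosets in $V$, we find one that meets $\Omega$ in at least $2^{\dim V}|\Omega|/\hgt(V)$ points. These points lie in the intersection of $[-\frac12,\frac12)^n$ with a coset of $\frac12\Z^n$, which is a set of the form $w+\frac14\{-1,1\}^n$. Hence $K-4w$ contains at least that many sign vectors. Dividing by $2^n$ gives the lower bound.

For the upper bound, take $k=\max(1,-\log\LL(X,K))$. Theorem~\ref{thm: inverse} gives $\VV(CK)\ge e^{-Ck}$, while $\LL(X,K)\le e^{1-k}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: general}]
We use the Bernoulli decomposition of \cite{AGKW}. Let $q_i$ be the quantile function of $\xi_i$, and let $\tau_i$ be independent, uniform in $(0,\frac12)$, and independent of $X$. Then $\xi$ has the same law as $Y+DX$, where
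$$
Y_i=\tfrac12\big(q_i(\tau_i+\tfrac12)+q_i(\tau_i)\big),\qquad
D_{ii}=\tfrac12\big(q_i(\tau_i+\tfrac12)-q_i(\tau_i)\big).
$$
The interval $[q_i(\tau_i),q_i(\tau_i+\frac12)]$ has mass at least $1/2$ under the law of $\xi_i$, so $D_{ii}\ge1$. Conditioning on the $\tau_i$ gives $\LL(\xi,K)\le\E\LL(X,D^{-1}K)$. Apply Theorem~\ref{thm: inverse} to a realization of $D$ with $\LL(X,D^{-1}K)\ge e^{-k}$.
\end{proof}

\section{Notation and standard tools}\label{s: tools}

We write $P_E$ for the orthogonal projection onto $E$, $h_K$ for the support function of $K$, and $\|\cdot\|_K$ for its gauge. For a random vector $Z$ we put $\|Z\|_{L_2}=(\E\|Z\|_2^2)^{1/2}$. The vector $G$ is standard Gaussian and $U$ is uniform in $[-1,1]^n$. The probabilistic facts below can be found in \cite{LT}, and the geometric ones in \cite{Pisier}.

\subsection{Random signs}
By Jensen's inequality, every convex function $f$ satisfies
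\begin{equation}\label{eq: convex}
\E f(U)\le\E f(X)\le \E f(2G).
\end{equation}
If $Z$ is $X$ or $U$, then $\E e^{\ip{Z}{v}}\le e^{\|v\|_2^2/2}$. Consequently,
\begin{equation}\label{eq: mean}
\big\|\E[Z\mid\Omega]\big\|_2\le\sqrt{2m}\quad\text{for every event with }\P(\Omega)\ge e^{-m}.
\end{equation}
We use Talagrand's concentration inequality in the following form. Let $f\ge0$ be convex and $1$-Lipschitz, and let $\P\{f(X)\le b\}\ge e^{-k}$ with $k\ge1$. Then
\begin{equation}\label{eq: Talagrand}
\|f(X)\|_{L_2}\le b+C\sqrt k,\qquad \P\{f(X)>b+C\sqrt k\}\le e^{-2k}.
\end{equation}

The noise operator $T_\rho$, $0<\rho<1$, multiplies the component of degree $j$ of a function of $X$ (or of $G$) by $\rho^j$. It is an averaging operator, so it preserves the property of taking values in a given closed convex set. Bonami's inequality states that $\|T_{1/2}f\|_{L_4}\le\|f\|_{L_2}$ for real functions of $X$.

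\subsection{Volumes and lattices}
A Euclidean ball of radius $R$ has volume at most $e^{\pi R^2}$ in any dimension. A ball of radius $\sqrt d$ in $\R^d$ has volume at least $1$. By Milman's theorem, every symmetric convex body $D\subset\R^d$ has an {\em $M$-ellipsoid} $\mathcal D$, which is centered at the origin and satisfies
\begin{equation}\label{eq: M}
N(D,\mathcal D)\le e^{Cd},\qquad N(\mathcal D,D)\le e^{Cd}.
\end{equation}

If $V$ is rational, then $\hgt(V^\perp)=\hgt(V)$, and $P_{V^\perp}\Z^n$ is a lattice of determinant $1/\hgt(V)$. There are finitely many rational subspaces of $\R^n$ of bounded height. See \cite{Schmidt} for these facts. The lattice $P_{V^\perp}\Z^n$ is generated by vectors of length at most $1$, so its covering radius is at most $\frac12\sqrt{\codim V}$. Comparing volumes, we obtain
\begin{equation}\label{eq: count}
\#\big(P_{V^\perp}\Z^n\cap RB_2\big)\le \exp\big(C(R^2+\codim V)\big)\,\hgt(V).
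\end{equation}

\section{Theorem~\ref{thm: inverse} for quadratic forms of low rank}\label{s: ellipsoids}

For a symmetric matrix $\Sigma$ and a subspace $V$, let $\Sigma|_V$ be the restriction of its quadratic form to $V$.

\begin{proposition}\label{prop: ellipsoid}
Let $A$ be a $k\times n$ matrix, and assume that $\P\{\|AX-u\|_2\le\sqrt k\}\ge e^{-k}$ for some $u\in\R^k$. Then there is a rational subspace $V\subset\R^n$ with $\codim V\le Ck$ and
$$
\hgt(V)\cdot\det\big((I+A^\tran A)|_V\big)^{1/2}\le e^{Ck}.
$$
\end{proposition}

We need two deep results. The first is the weak polynomial Freiman--Ruzsa theorem over the integers.

\begin{theorem}[Gowers, Green, Manners and Tao {\cite[Theorem 1.3]{GGMT}}]\label{thm: PFR}
Let $\mathcal Z\subset\Z^n$ be a finite nonempty set with $\#(\mathcal Z+\mathcal Z)\le e^{\ell}\,\#\mathcal Z$, $\ell\ge1$. Then some affine subspace of dimension at most $C\ell$ contains at least $e^{-C\ell}\,\#\mathcal Z$ points of $\mathcal Z$.
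\end{theorem}

The second concerns {\em stable} lattices, those of determinant $1$ all of whose sublattices have determinant at least $1$. Regev and Stephens-Davidowitz \cite[Section 6]{RS} bounded their covering radius in terms of the slicing constant. That constant is bounded by the theorem of Klartag and Lehec \cite{KL}, which builds on \cite{Guan}.

\begin{theorem}[\cite{RS, KL}]\label{thm: stable}
A stable lattice of rank $r$ has covering radius at most $C\sqrt r$.
\end{theorem}

The arguments of \cite{RS} turn this into a bound on the Gaussian mass $\theta(\Gamma)=\sum_{x\in\Gamma}e^{-\pi\|x\|_2^2}$. We recall them briefly.

\begin{lemma}[Reverse Minkowski inequality]\label{lem: RM}
Every lattice $\Gamma$ of rank $r$ has a sublattice $\Gamma'$, possibly zero, such that $\det\Gamma'\le e^{Cr}/\theta(\Gamma)$.
\end{lemma}

\begin{proof}
Suppose first that $\Gamma$ is stable. Its Voronoi cell $\mathcal C$ is symmetric, has volume $1$, and lies in the ball of radius $C\sqrt r$. Hence
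$$
1=\sum_{x\in\Gamma}\int_{\mathcal C}e^{-\pi\|x+w\|_2^2}\,dw\ge\theta(\Gamma)\int_{\mathcal C}e^{-\pi\|w\|_2^2}\,dw\ge\theta(\Gamma)e^{-Cr}.
$$
By Poisson summation, $\theta(\alpha\Gamma)\le\max(1,\alpha^{-r})\,e^{Cr}$ for every $\alpha>0$.

A general lattice has a canonical filtration $0=\Gamma_0\subset\cdots\subset\Gamma_s=\Gamma$. Each quotient $\Gamma_i/\Gamma_{i-1}$ is $\alpha_i$ times a stable lattice of some rank $r_i$, and $\alpha_1<\cdots<\alpha_s$. Moreover $\theta(\Gamma)\le\prod_i\theta(\Gamma_i/\Gamma_{i-1})$; see \cite[Section 2]{RS}. If $j$ is the number of $\alpha_i$ less than $1$, then $\theta(\Gamma)\le e^{Cr}\prod_{i\le j}\alpha_i^{-r_i}=e^{Cr}/\det\Gamma_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: ellipsoid}]
Let $a_1,\ldots,a_n$ be the columns of $A$, and let $G$ be standard Gaussian in $\R^k$.

\smallskip
{\bf 1. Fourier transform.}
Put $\Phi(g)=\frac12\sum_i\sin^2\ip{a_i}{g}$ and $p=\E e^{-\Phi(G)}$. Since $|\cos y|\le e^{-\frac12\sin^2y}$,
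$$
e^{-3k/2}\le\E e^{-\|AX-u\|_2^2/2}=\E e^{i\ip{G}{AX-u}}\le\E\prod_{j}|\cos\ip{a_j}{G}|\le p.
$$
Write $\E_*f=p^{-1}\E[f(G)e^{-\Phi(G)}]$. Jensen's inequality gives $\E_*\Phi\le\log\E_*e^{\Phi}=\log(1/p)\le3k/2$.

\smallskip
{\bf 2. Correlation.}
Let $\mathcal P$ consist of the summable combinations of the functions $\cos\ip{w}{g}$, $w\in\R^k$, with nonnegative coefficients. This class is closed under products. It contains $e^{-\Phi}$, because $-\Phi=-\frac n4+\frac14\sum_i\cos2\ip{a_i}{g}$. In particular $\E_*f\ge0$ on $\mathcal P$. We also have Ginibre's inequality \cite{Ginibre}:
\begin{equation}\label{eq: Ginibre}
\E_*(f_1f_2)\ge\E_*f_1\cdot\E_*f_2\quad\text{for } f_1,f_2\in\mathcal P.
\end{equation}
It suffices to check it for $f_j(g)=\cos\ip{w_j}{g}$. Write two independent copies of $G$ as $Y+Y'$ and $Y-Y'$, where $Y$ and $Y'$ are independent $N(0,I/2)$ vectors. Let $s(y)=\sin\ip{w_1}{y}\sin\ip{w_2}{y}$. The covariance of $f_1$ and $f_2$ is a positive multiple of
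$$
\E\, s(Y)s(Y')\exp\Big(\frac12\sum_i\cos2\ip{a_i}{Y}\cos2\ip{a_i}{Y'}\Big).
$$
Expanding the exponential gives a sum of squares with positive coefficients, and \eqref{eq: Ginibre} follows.

Fix a smooth $\pi$-periodic even function $\psi\ge0$ with nonnegative Fourier coefficients, such that $\psi(0)=1$ and $\psi(y)=0$ when $\dist(y,\pi\Z)>0.1$. A normalized autocorrelation of a narrow bump will do. Then $1-C\sin^2y\le\psi(y)\le1$. Also $\E_*\psi(\ip{a_i}{g})$ is at least the constant Fourier coefficient of $\psi$, which is positive. These two lower bounds give
$$
\E_*\psi(\ip{a_i}{g})\ge\exp\big(-C\E_*\sin^2\ip{a_i}{g}\big).
$$
By \eqref{eq: Ginibre} and Step 1,
$$
\E\Big[e^{-\Phi(G)}\prod_i\psi(\ip{a_i}{G})\Big]\ge p\,e^{-C\E_*\Phi}\ge e^{-Ck}.
$$
If $C'$ is large, the events $\{\Phi(G)>C'k\}$ and $\{\|G\|_2^2>C'k\}$ contribute at most half of this amount. We conclude that there is a set $S\subset\R^k$ with $|S|\ge e^{-Ck}$ such that every $g\in S$ has a vector $z(g)\in\Z^n$ with
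\begin{equation}\label{eq: rounding}
\|A^\tran g-\pi z(g)\|_\infty\le0.1,\qquad \|g\|_2^2+\|A^\tran g-\pi z(g)\|_2^2\le Ck.
\end{equation}

\smallskip
{\bf 3. Small doubling.}
Let $\mathcal Z=z(S)$ and $v=\det(I+AA^\tran)^{1/2}=\det(I+A^\tran A)^{1/2}$. For a fixed value of $z(g)$, the second condition in \eqref{eq: rounding} confines $g$ to an ellipsoid of volume at most $e^{Ck}/v$. Thus $\#\mathcal Z\ge e^{-Ck}v$.

Consider $\mathcal K=\{g:\|g\|_\infty\le1,\ \|A^\tran g\|_\infty\le1\}$. The map $g\mapsto(g,A^\tran g)$ multiplies volumes by $v$ and sends $\mathcal K$ to a central section of $[-1,1]^{k+n}$. Vaaler's theorem \cite{Vaaler} gives $|\mathcal K|\ge2^k/v$. For each $z\in\mathcal Z+\mathcal Z$ choose $g_z\in S+S$ with $\|A^\tran g_z-\pi z\|_\infty\le0.2$. The sets $g_z+\mathcal K$ are disjoint since $1.2<\pi/2$, and they lie in a ball of radius $C\sqrt k$. Therefore
$$
\#(\mathcal Z+\mathcal Z)\le e^{Ck}v\le e^{Ck}\,\#\mathcal Z.
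$$

\smallskip
{\bf 4. The subspace.}
Equip $\R^n$ with the Euclidean structure given by $\Sigma=(I+A^\tran A)^{-1}$. The matrix $[A^\tran\ I]$ is a contraction from $\ell_2^{k+n}$ to this space. So \eqref{eq: rounding} implies $z^\tran\Sigma z\le Ck$ on $\mathcal Z$. Apply Theorem~\ref{thm: PFR}, and subtract one of the resulting points from all of them. We get a lattice $\Gamma\subset\Z^n$ of rank at most $Ck$ that has at least $e^{-Ck}v$ points with $z^\tran\Sigma z\le Ck$. In the new structure, $\theta(\Gamma)\ge e^{-Ck}v$.

Let $W$ be the span of the sublattice provided by Lemma~\ref{lem: RM}. The lattice $W\cap\Z^n$ contains that sublattice, so
$$
\hgt(W)\det(\Sigma|_W)^{1/2}\le e^{Ck}/v.
$$
Take $V=W^\perp$. Then $\hgt(V)=\hgt(W)$, and Jacobi's identity for complementary minors gives $\det(\Sigma|_W)=\det((I+A^\tran A)|_V)/v^2$. This completes the proof.
\end{proof}

\section{Toward Theorem~\ref{thm: thin}. Removal of thin directions}\label{s: thin}

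In this section and the next, $K$ is a symmetric convex body in $\R^n$. For a subspace $E$ define
$$
\Delta_E(K)=\big\|\dist(P_EX,K\cap E)\big\|_{L_2}.
$$
Our goal is the following statement.

\begin{proposition}[Reduction of the distance]\label{prop: step}
There are absolute constants $\kappa,C_0\ge1$ with the following property. If $k\ge1$ is an integer and $\Delta_E(K)\le\sqrt k$, then there is a subspace $E'\subset E$ with $\dim E-\dim E'\le\kappa k$ and
$$
\Delta_{E'}(C_0K)\le\sqrt k/3.
$$
\end{proposition}

\subsection{Passing to sections}

The first lemma replaces a random point of $K$ by a short one without changing its projection.

\begin{lemma}[Lifting]\label{lem: lifting}
Let $K$ and $L$ be symmetric convex bodies in a subspace $E$, let $y$ be a random vector in $K$, and let $m\ge1$. Assume that $\E[y\mid\Omega]\in L$ whenever $\P(\Omega)\ge e^{-3m}$. Then for every subspace $F\subset E$ with $\dim F\le m$,
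$$
\P\{P_Fy\in2P_F(K\cap L)\}\ge1/2.
$$
\end{lemma}

\begin{proof}
Let $D=P_F(K\cap L)$. Its polar in $F$ contains a $\frac12$-net $\mathcal N$, in the polar norm, with at most $5^m$ points. Then $\|w\|_D\le2\max_{u\in\mathcal N}\ip{w}{u}$ for $w\in F$. For $u\in\mathcal N$, the event $\{\ip{y}{u}>1\}$ has probability less than $e^{-3m}$. Otherwise the conditional mean of $y$ on this event would be a point of $K\cap L$ whose inner product with $u$ exceeds $1$. The union bound finishes the proof, since $5^me^{-3m}\le1/2$.
\end{proof}

\begin{lemma}[Sections]\label{lem: sections}
Let $\Delta_E(K)\le\sqrt k$ and $1\le k\le m$. Let $F\subset E$ have dimension at most $m$, and set $K_0=K\cap E\cap\sqrt m\,B_2$. Then
\begin{enumerate}[(i)]
\item $\P\{P_FU\in10P_FK_0+2\sqrt k\,B_2\}\ge3/8$;
\item $\Delta_{E\cap F^\perp}(11K)\le C\sqrt m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be $X$ or $U$, and let $y$ be the point of $K\cap E$ nearest to $P_EZ$. By \eqref{eq: convex} and Markov's inequality, the event $\Omega_0=\{\|P_EZ-y\|_2\le2\sqrt k\}$ has probability at least $3/4$. If $\Omega\subset\Omega_0$ and $\P(\Omega\mid\Omega_0)\ge e^{-3m}$, then \eqref{eq: mean} gives
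$$
\|\E[y\mid\Omega]\|_2\le\sqrt{8m}+2\sqrt k\le5\sqrt m.
$$
Apply Lemma~\ref{lem: lifting} conditionally on $\Omega_0$. With probability at least $3/8$, the event $\Omega_0$ holds and there is $y'\in10K_0$ with $P_Fy'=P_Fy$. For $Z=U$ this proves (i).

Now let $Z=X$ and $E'=E\cap F^\perp$. On the same event, $y-y'\in11K\cap E'$ and
$$
\|P_{E'}X-(y-y')\|_2\le\|P_EX-y\|_2+\|y'\|_2\le12\sqrt m.
$$
Part (ii) follows from \eqref{eq: Talagrand}.
\end{proof}

\subsection{Choice of the subspace}

We now find a section of $K$ whose projections of dimension at most $k$ are all wide.

\begin{lemma}\label{lem: wide}
There are absolute constants $\kappa,C_1\ge1$ and $c_1>0$ with the following property. If $k\ge1$ is an integer and $\Delta_E(K)\le\sqrt k$, then there is $E'\subset E$ with $\dim E-\dim E'\le\kappa k$ such that
\begin{equation}\label{eq: F1}
\Delta_{E'}(11K)\le C_1\sqrt k,
\end{equation}
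and such that $K_1=K\cap E'\cap C_1\sqrt k\,B_2$ satisfies
\begin{equation}\label{eq: F2}
\E h_{K_1}(P_{F'}G)\ge c_1\dim F'\quad\text{for all } F'\subset E' \text{ with } \dim F'\le k.
\end{equation}
\end{lemma}

\begin{proof}
Let $a$ and $\kappa$ be large constants, to be fixed in Step 1. The constants $C$ in that step do not depend on them. Put $m=(\kappa+1)k$ and $K_0=K\cap E\cap\sqrt m\,B_2$. By compactness, we can choose a subspace $F\subset E$ that minimizes
$$
e^{a\dim F}\,|P_FK_0|\quad\text{subject to } \dim F\le m.
$$

{\bf 1. The dimension of $F$.}
Suppose that $d=\dim F>\kappa k$. Let $D=P_FK_0$, and let $\alpha_1\sqrt d\ge\cdots\ge\alpha_d\sqrt d$ be the semiaxes of an $M$-ellipsoid of $D$. Put $j=\lceil d/2\rceil$, and let $F_1$ be the span of the last $d-j$ axes. By \eqref{eq: M},
$$
|D|\ge e^{-Cd}\prod_{i\le d}\alpha_i,\qquad |P_{F_1}D|\le e^{Cd}\prod_{i>j}\alpha_i.
$$
Minimality gives $|D|\le e^{-aj}|P_{F_1}D|$. Hence $\prod_{i\le j}\alpha_i\le e^{Cd-aj}$, and so $\alpha_j\le Ce^{-a}$. It follows that $P_{F_1}D$ is covered by $e^{Cd}$ balls of radius $Ce^{-a}\sqrt d$.

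By Lemma~\ref{lem: sections}(i), with probability at least $3/8$ the vector $P_{F_1}U$ lies in a union of $e^{Cd}$ balls of radius $C(e^{-a}+\kappa^{-1/2})\sqrt d$. Theorem~\ref{thm: RV} bounds the density of $P_{F_1}U$ by $C^d$. Therefore
$$
3/8\le e^{Cd}\big(e^{-a}+\kappa^{-1/2}\big)^{\lfloor d/2\rfloor}.
$$
This fails when $a$ and $\kappa$ are large enough, and we fix them so. Thus $\dim F\le\kappa k$.

\smallskip
{\bf 2. The section.}
Let $E'=E\cap F^\perp$. Then \eqref{eq: F1} follows from Lemma~\ref{lem: sections}(ii), and we may take $C_1\ge\sqrt{\kappa+1}$. If $F'\subset E'$ and $\dim F'\le k$, then $F\oplus F'$ is admissible in the minimization. Among parallel sections of a symmetric convex body the central one is the largest, so Fubini's theorem gives
$$
|P_{F\oplus F'}K_0|\le|P_FK_0|\cdot|P_{F'}(K_0\cap E')|.
$$
By minimality, $|P_{F'}(K_0\cap E')|\ge e^{-a\dim F'}$. Urysohn's inequality states that $\E h_D(G)\ge cd\,|D|^{1/d}$ for a convex body $D$ in $\R^d$. Since $K_0\cap E'\subset K_1$, this yields \eqref{eq: F2}.
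\end{proof}

\subsection{Gaussian vectors}

The next lemma is the main step. Suppose that dilating $K$ fails to bring a Gaussian vector closer to it. Then the error of the nearest point map is nearly linear, and this exhibits a narrow projection of $K$.

\begin{lemma}\label{lem: Gaussian}
Assume \eqref{eq: F1} and \eqref{eq: F2}, with $k\ge1$ an integer. For every $\beta\ge1$ there is $t_*$, depending only on $\beta$, with the following property. If $M$ is an $n\times n$ matrix with range in $E'$ such that $\|M\|\le\beta$ and $\|M\|_\HS\le\beta\sqrt k$, then
$$
\big\|\dist(MG,t_*K\cap E')\big\|_{L_2}\le\sqrt k/\beta.
$$
\end{lemma}

\begin{proof}
Write $K$ for $K\cap E'$. The function $\phi(t)=\|\dist(MG,tK)\|_{L_2}$ is nonincreasing and bounded by $\beta\sqrt k$. Let $\rho\in(0,\frac14)$ be small, depending only on $\beta$. Choose $J$ with $(1-\rho)^J\le\beta^{-2}$, and put $t_*=\rho^{-J-1}$. Suppose that $\phi(t_*)>\sqrt k/\beta$. Then one of the numbers $t=\rho^{-1},\ldots,\rho^{-J}$ satisfies
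\begin{equation}\label{eq: plateau}
\phi(t/\rho)\ge(1-\rho)\phi(t),\qquad \phi(t)>\sqrt k/\beta.
\end{equation}
Let $y$ be the point of $tK$ nearest to $MG$, and let $R=MG-y$. We have $t\,h_K(R)=\ip{y}{R}\le\|MG\|_2^2$, so
\begin{equation}\label{eq: certificate}
\E h_K(R)\le\rho\beta^2k.
\end{equation}

{\bf 1. The error is nearly linear.}
The vector $R$ is an odd $\beta$-Lipschitz function of $G$ with values in $E'$. Write $R=HG+R'$, where $H=\E RG^\tran=\E\nabla R$. Then $\|H\|\le\beta$, the range of $H$ lies in $E'$, and $R'$ has no Hermite components of degree $0$ or $1$. Applying $\rho^{-1}T_\rho$ to the identity $MG=y+R$, we get
$$
MG=\rho^{-1}T_\rho y+HG+\rho^{-1}T_\rho R'.
$$
The first term lies in $(t/\rho)K$, and the last has $L_2$ norm at most $\rho\phi(t)$. Hence $\phi(t/\rho)\le\|H\|_\HS+\rho\phi(t)$. By \eqref{eq: plateau}, $\|H\|_\HS\ge(1-2\rho)\phi(t)$. Since $\phi(t)^2=\|H\|_\HS^2+\|R'\|_{L_2}^2$, we conclude that
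\begin{equation}\label{eq: linear}
\frac{\sqrt k}{2\beta}\le\|H\|_\HS\le\beta\sqrt k,\qquad \|R'\|_{L_2}\le2\beta\sqrt{\rho k}.
\end{equation}

{\bf 2. Small singular values of $H$.}
Let $\e>0$, and let $H_1$ be the part of the singular value decomposition of $H$ with singular values at most $\e$. Put $M_1=H_1/\e$. With $G'$ an independent copy of $G$, define
$$
X'=\sign\big(M_1G+(I-M_1M_1^\tran)^{1/2}G'\big),\qquad \zeta=\E[X'\mid G].
$$
The vector $X'$ is uniform in $\{-1,1\}^n$, and $\E\zeta G^\tran=\sqrt{2/\pi}\,M_1$. Let $\mu_i$ be the norm of the $i$-th row of $M_1$. The coordinate $\zeta_i$ is the function $T_{\mu_i}\sign$ evaluated at a standard normal variable, so its $L_2$ norm is at most $\mu_i$. Thus $\|\zeta\|_{L_2}\le\|M_1\|_\HS$, and \eqref{eq: linear} gives
$$
\E\ip{X'}{R}=\E\ip{\zeta}{HG}+\E\ip{\zeta}{R'}\ge\e^{-1}\Big(\sqrt{2/\pi}\,\|H_1\|_\HS^2-2\sqrt\rho\,\beta^2k\Big).
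$$
On the other hand, $R\in E'$, so \eqref{eq: F1} and \eqref{eq: certificate} give
$$
\E\ip{X'}{R}=\E\ip{P_{E'}X'}{R}\le11\E h_K(R)+C_1\sqrt k\,\|R\|_{L_2}\le C\beta^2k.
$$
Hence $\|H_1\|_\HS^2\le C(\e+\sqrt\rho)\beta^2k$. Fix $\e=\e(\beta)$ so that this is at most $k/(8\beta^2)$ for all sufficiently small $\rho$.

\smallskip
{\bf 3. Large singular values of $H$.}
By \eqref{eq: linear} and Step 2, the squares of the singular values above $\e$ sum to at least $k/(8\beta^2)$. As $\|H\|\le\beta$, there are at least $d=\lceil k/(8\beta^4)\rceil$ such values. Note that $d\le k$. So there is a $d$-dimensional subspace $F'\subset E'$ with $HH^\tran\succeq\e^2P_{F'}$. By Jensen's inequality, $\E h_{K_1}(HG)\ge\e\E h_{K_1}(P_{F'}G)$. Using \eqref{eq: F2}, \eqref{eq: certificate} and \eqref{eq: linear}, we obtain
$$
\frac{c_1\e k}{8\beta^4}\le\E h_{K_1}(HG)\le\E h_K(R)+C_1\sqrt k\,\|R'\|_{L_2}\le\big(\rho\beta^2+2C_1\beta\sqrt\rho\big)k.
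$$
This is impossible if $\rho$ is small enough in terms of $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: step}]
Take $E'$ from Lemma~\ref{lem: wide}, and write $K$ for $K\cap E'$. Let $R_0$ be the difference between $P_{E'}U$ and the nearest point of $11K$. It is an odd $1$-Lipschitz function of $U$. By \eqref{eq: convex} and \eqref{eq: F1}, $\|R_0\|_{L_2}\le C_1\sqrt k$.

Realize $X$ as $\sign U$, so that $X=2\E[U\mid X]$, and let $R=2\E[R_0\mid X]$. Then
$$
y:=P_{E'}X-R\in22K,\qquad \|R\|_{L_2}\le2C_1\sqrt k.
$$
Write $R=HX+R'$, where $H=\E RX^\tran=2\E R_0X^\tran$. Then $\|H\|_\HS\le2C_1\sqrt k$, and $R'$ has no Walsh components of degree $0$ or $1$. The Poincar\'e inequality on $[-1,1]^n$ gives $\E\ip{R_0}{u}^2\le1$ for unit vectors $u$. Hence $\|H\|\le2$.

Apply $\rho^{-1}T_\rho$ with $\rho=1/(12C_1)$:
$$
P_{E'}X=\rho^{-1}T_\rho y+HX+\rho^{-1}T_\rho R'.
$$
The first term lies in $(22/\rho)K$, and the last has $L_2$ norm at most $\sqrt k/6$. For the middle term, use \eqref{eq: convex} and then Lemma~\ref{lem: Gaussian} with $M=2H$ and $\beta=6C_1$. This gives $\|\dist(HX,t_*K)\|_{L_2}\le\sqrt k/6$. The proposition follows with $C_0=22/\rho+t_*$.
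\end{proof}

\section{Theorem~\ref{thm: thin}. Covering numbers}\label{s: covering}

We start with a dual Sudakov inequality for random signs. The proof follows the usual Gaussian argument \cite{LT}, with biased signs in place of shifts.

\begin{lemma}\label{lem: Sudakov}
Let $D$ be a symmetric convex body in a subspace $E$ with $\E\|P_EX\|_D\le2$. Then $N(L_s\cap E,16D)\le4e^{2s}$ for every $s\ge1$.
\end{lemma}

\begin{proof}
For $z\in L_s\cap E$, let $X_z$ be a vector of independent signs with mean $z$. By symmetrization and contraction, $\E\|P_EX_z-z\|_D\le4$. So the set $\Omega_z=\{x:\|P_Ex-z\|_D\le8\}$ contains $X_z$ with probability at least $1/2$. The relative entropy of $X_z$ with respect to $X$ is at most $\|z\|_2^2\le s$. By the data processing inequality,
$$
s\ge\tfrac12\log\frac1{\P\{X\in\Omega_z\}}-\log2,
$$
that is, $\P\{X\in\Omega_z\}\ge e^{-2s}/4$. The sets $\Omega_z$ are disjoint for points $z$ at mutual $D$-distances greater than $16$. A maximal family of such points gives the covering.
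\end{proof}

This lemma cannot be iterated with Euclidean errors, because the dilates of an error need not stay in $B_\infty$. We therefore place the errors in a body whose points have few possible roundings.

\begin{lemma}[Shape of the error]\label{lem: error}
Let $\Delta_E(K)\le\sqrt s/3$, $s\ge1$. Then there is a symmetric convex body $D$ in $E$, contained in $\sqrt s\,B_2$, such that
\begin{enumerate}[(i)]
\item $\E\|P_EX\|_{(2K\cap E)+D}\le2$;
\item $N(\Lambda D,\,L_{4\Lambda^2s}\cap E)\le e^{19\Lambda^4s}$ for every $\Lambda\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P_EX=y+R_0$, where $y$ is the nearest point of $K\cap E$. Applying $2T_{1/2}$, we see that $P_EX\in(2K\cap E)+R$ with $R=2T_{1/2}R_0\in E$. By Bonami's inequality there are $\sigma_i>0$ with $\|R_i\|_{L_4}\le\sigma_i$ and $\sum_i\sigma_i^2=s$. Define
$$
D=\Big\{z\in E:\ \sum_i z_i^4/\sigma_i^2\le s\Big\}.
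$$
The Cauchy--Schwarz inequality gives $D\subset\sqrt s\,B_2$. Also $\E\|R\|_D^4\le1$, and this proves (i).

For $z\in\Lambda D$, let $w$ be a nearest integer vector. Then $|w_i|\le2|z_i|$, so $\sum_iw_i^4/\sigma_i^2\le16\Lambda^4s$. The number of integer vectors with this property is at most
$$
e^{16\Lambda^4s}\prod_i\sum_{l\in\Z}e^{-l^4/\sigma_i^2}\le e^{16\Lambda^4s}\prod_i(1+3\sigma_i^2)\le e^{19\Lambda^4s},
$$
where we used $e^{-x}\le1/x$. Two points of $\Lambda D$ with the same $w$ differ by an element of $B_\infty\cap2\Lambda\sqrt s\,B_2\cap E$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: thin}]
Let $2^J$ be the least power of two that is at least $k$, and put $k_j=2^{J-j}$.

\smallskip
{\bf 1. One subspace for all scales.}
Repeated use of Proposition~\ref{prop: step} gives subspaces $\R^n=E_0\supset\cdots\supset E_{J+1}=:E$ such that
$$
\Delta_{E_j}(C_0^jK)\le\sqrt{k_j},\qquad \dim E_j-\dim E_{j+1}\le\kappa k_j\qquad(0\le j\le J),
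$$
and $\Delta_E(C_0^{J+1}K)\le1/3$. The codimension of $E$ in $E_j$ is at most $2\kappa k_j$. In particular $\codim E\le Ck$. Lemma~\ref{lem: sections}(ii) yields
\begin{equation}\label{eq: decay}
\Delta_E(11C_0^jK)\le C\sqrt{k_j},\qquad 0\le j\le J.
\end{equation}

For any symmetric convex body $K'$ and any unit vector $u\in E$, we have $1=\|\ip{X}{u}\|_{L_2}\le h_{K'\cap E}(u)+\Delta_E(K')$. Taking $K'=C_0^{J+1}K$, we obtain
\begin{equation}\label{eq: inradius}
B_2\cap E\subset2C_0^{J+1}K.
\end{equation}

{\bf 2. Chaining.}
Put $K^{(j)}=22C_0^jK\cap E$. Let $D_j$ be the body obtained from \eqref{eq: decay} and Lemma~\ref{lem: error}, with $s=Ck_j$. By part (i) of that lemma and Lemma~\ref{lem: Sudakov},
\begin{equation}\label{eq: one level}
N\big(L_s\cap E,\,16(K^{(j)}+D_j)\big)\le4e^{2s}\quad\text{for all } s\ge1.
\end{equation}
Let $\lambda=2C_0$. Apply Lemma~\ref{lem: error}(ii) to $D_j$ with $\Lambda=16\lambda$, and then apply \eqref{eq: one level} at level $j+1$. This gives
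$$
N\big(D_j,\ \lambda^{-1}(K^{(j+1)}+D_{j+1})\big)\le e^{Ck_j},\qquad 0\le j<J.
$$
By induction, $D_0$ is covered by $\exp(C\sum_jk_j)\le e^{Ck}$ translates of
$$
\sum_{j=1}^J\lambda^{-j}K^{(j)}+\lambda^{-J}D_J.
$$
Here $\lambda^{-j}K^{(j)}\subset22\cdot2^{-j}K$. Since $D_J\subset CB_2\cap E$, the inclusion \eqref{eq: inradius} gives $\lambda^{-J}D_J\subset CK$. Thus $N(D_0,CK)\le e^{Ck}$. Combining this with \eqref{eq: one level} for $j=0$ and $s=m$ completes the proof.
\end{proof}

\section{Theorems~\ref{thm: inverse} and \ref{thm: cover}: completion of the proof}\label{s: proof}

Let $S$ be a set of at least $e^{-k}2^n$ sign vectors contained in a translate of $K$. For $\delta\in(0,1)$ the body
$$
K_\delta=(2K\cap2B_\infty)+\delta B_2
$$
contains $S-S$. It suffices to prove both conclusions for $K_\delta$, with constants independent of $\delta$. Indeed, there are finitely many rational subspaces of bounded height and finitely many families of subsets of the discrete cube. So the same choices work along a sequence $\delta\to0$, and we can pass to the limit because $K$ is closed. From now on we assume that $K$ is a symmetric convex body with
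$$
S-S\subset K\subset3B_\infty.
$$

We will use the following observation twice. Let $S'$ be a set of at least $e^{-\ell}2^n$ sign vectors, $\ell\ge1$, and let $K'$ be a closed convex set containing $S'-S'$. The barycenter $b$ of $S'$ satisfies $S'-b\subset K'$, and $\|b\|_2\le\sqrt{2\ell}$ by \eqref{eq: mean}. So \eqref{eq: Talagrand} gives
\begin{equation}\label{eq: near}
\|\dist(X,K')\|_{L_2}\le C\sqrt\ell,\qquad \P\{\dist(X,K')>C\sqrt\ell\}\le e^{-\ell}.
\end{equation}

{\bf 1. Thin directions.}
By \eqref{eq: near}, Theorem~\ref{thm: thin} applies to $K$ with $Ck$ in place of $k$. We obtain a subspace $E$ and an integer $m$ with $k\le m\le Ck$ such that $F=E^\perp$ has dimension at most $m$, and $L=L_m$ satisfies
\begin{equation}\label{eq: cover E}
N(L\cap E,CK)\le e^{Ck}.
\end{equation}
Let $D=P_F(K\cap L)$. Write an $M$-ellipsoid of $D$ as $\mathcal D=\{w\in F:\|Aw\|_2\le\sqrt m\}$, where $A=AP_F$ is an $m\times n$ matrix.

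\smallskip
{\bf 2. The rational subspace.}
Condition on $X\in S$, and let $y=X-b\in K$, where $b$ is the barycenter of $S$. An event of conditional probability at least $e^{-3m}$ has probability at least $e^{-4m}$. By \eqref{eq: mean}, the mean of $y$ on such an event lies in $5L$. Lemma~\ref{lem: lifting} shows that $P_Fy\in10D$ with conditional probability at least $1/2$. Since $10D$ is covered by $e^{Ck}$ translates of $\mathcal D$, there is $u$ with
$$
\P\{\|AX-u\|_2\le\sqrt m\}\ge e^{-Ck}.
$$
Add zero rows to $A$ and apply Proposition~\ref{prop: ellipsoid} with an integer of order $k$ in place of $k$. We get a rational subspace $V$ with
\begin{equation}\label{eq: V}
\codim V\le Ck,\qquad \hgt(V)\le e^{Ck},\qquad \det\big((I+A^\tran A)|_V\big)\le e^{Ck}.
\end{equation}
Put $W=V^\perp$ and $K_V=K\cap V$.

\smallskip
{\bf 3. Covering in $V$.}
Let $s_1,\ldots,s_m$ be the singular values of the restriction of $A$ to $V$, padded with zeros if necessary. The ellipsoid $A(\sqrt m\,B_2\cap V)$ is covered by $C^m\prod_j\max(1,s_j)$ balls of radius $\sqrt m$. By \eqref{eq: V} this number is at most $e^{Ck}$. So $P_F(L\cap V)$ is covered by $e^{Ck}$ translates of $\mathcal D$. By \eqref{eq: M}, it is also covered by $e^{Ck}$ translates of $D$.

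Suppose that $x,x'\in L\cap V$ project into the same translate of $D$. Then $x-x'=y+z$ with $y\in2(K\cap L)$ and $z\in E$, and necessarily $z\in4L$. Together with \eqref{eq: cover E}, this gives $N(L\cap V,CK)\le e^{Ck}$. Moving the centers into $V$ at the cost of doubling the radius, we get
\begin{equation}\label{eq: cover V}
N(L\cap V,CK_V)\le e^{Ck}.
\end{equation}

{\bf 4. The cube is close to $K_V$.}
We have $\E\|P_WX\|_2^2\le Ck$. By \eqref{eq: Talagrand}, at least half of the points $x\in S$ satisfy $\|P_Wx\|_2\le C\sqrt k$. By \eqref{eq: count} and \eqref{eq: V}, these projections take at most $e^{Ck}$ values. Hence there is a set $S'\subset S$ of at least $e^{-Ck}2^n$ points with $S'-S'\subset K_V$. So \eqref{eq: near} holds for $K_V$ with $\ell=Ck\ge k$.

Since $K\subset3B_\infty$, a point of $B_\infty$ within distance $C\sqrt k$ of $K_V$ belongs to $\Omega:=K_V+C_2L$, for a suitable constant $C_2$. Using \eqref{eq: near} for $X$, and also \eqref{eq: convex} and Markov's inequality for $U/2$, we conclude that
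\begin{equation}\label{eq: Omega}
\P\{X\in\Omega\}\ge1-e^{-k},\qquad |Q\cap\Omega|\ge1/2.
\end{equation}
The projection $P_W\Omega$ lies in the ball of radius $C\sqrt k$. For $w\in W$, the slice $\Omega\cap(w+V)$ lies in a translate of $K_V+2C_2(L\cap V)$. By \eqref{eq: cover V},
\begin{equation}\label{eq: slices}
N\big(\Omega\cap(w+V),\,CK_V\big)\le e^{Ck}\quad\text{for all } w\in W.
\end{equation}

{\bf 5. Conclusion.}
By \eqref{eq: count}, at most $e^{Ck}$ of the slices of $\Omega$ contain integer points. Theorem~\ref{thm: cover} now follows from \eqref{eq: slices} and the first bound in \eqref{eq: Omega}.

The set $P_W\Omega$ has volume at most $e^{Ck}$. By the second bound in \eqref{eq: Omega} and Fubini's theorem, some slice of $Q\cap\Omega$ has $\dim V$-dimensional volume at least $e^{-Ck}$. By \eqref{eq: slices}, there is $x$ with $|Q\cap(x+CK_V)|\ge e^{-Ck}$. Finally,
$$
Q\cap CK_V\supset\tfrac12\big(Q\cap(x+CK_V)\big)+\tfrac12\big(Q\cap(-x+CK_V)\big),
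$$
and the two sets on the right have equal volumes. The Brunn--Minkowski inequality gives $|CK\cap V\cap Q|\ge e^{-Ck}$. Together with \eqref{eq: V}, this proves Theorem~\ref{thm: inverse}. \qed

\end{document}
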